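\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\allowdisplaybreaks

\title{Projected position operators can be gapped in non-periodic insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

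\begin{abstract}
In one dimension, the eigenfunctions of the projected position operator $PXP$ are exponentially localized Wannier functions for any insulator with Fermi projector $P$. Lu, Stubbs and Watson extended this construction to higher dimensions under the assumption that $PXP$ has uniform spectral gaps, and asked which general hypotheses guarantee such gaps. We answer this question when the coordinate function may be changed by a bounded function $W$. For every real insulator in two or three dimensions, periodic or not, there is a $W$ such that $P(X+W)P$ has uniform spectral gaps. For a two-dimensional insulator without time-reversal symmetry whose density is bounded below, such a $W$ exists if and only if the Chern marker vanishes. In both cases, exponentially localized Wannier functions are obtained by diagonalizing projected multiplication operators, and no localized basis is assumed in advance. The proof converts the problem into one about a scattering network with random phases, whose transmission we show to vanish at large scales.
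\end{abstract}

\maketitle

\section{Introduction}

Wannier functions describe the occupied states of an insulator by an orthonormal basis of localized orbitals. For a crystal they come from Bloch functions. Without periodicity, the most direct substitute is Kivelson's proposal \cite{Kivelson}: compress the position operator $X$ to the range of the Fermi projector $P$, and diagonalize it. This needs no choice of gauge, no initial guess and no optimization. Its theoretical status is as follows.
\begin{itemize}
\item In one dimension it always gives an exponentially localized basis \cite{NN}.
\item In higher dimensions one diagonalizes $PXP$, splits its spectrum into bands, and repeats within each band using the next coordinate. This is the iterated projected position (IPP) algorithm. It succeeds provided the operators involved have \emph{uniform spectral gaps} \cite{LSW,SWL}.
\item In two dimensions, Lu and Stubbs \cite{LS} obtain these gaps after replacing $X$ by an operator $\widehat X$ built from an algebraically localized basis. Such a basis has to be given, and $\widehat X$ is not a multiplication operator.
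\end{itemize}
The first open question in \cite{LSW} asks for general hypotheses under which projected position operators have gaps.

We show that it is enough to add a bounded function to the coordinate. Informally,
\begin{align*}
d\le 3:&\quad P\text{ is real}&&\Longrightarrow\quad \exists\,W\in L^\infty:\ P(X+W)P\text{ has uniform spectral gaps},\\
d=2:&\quad \text{the Chern marker vanishes}&&\Longleftrightarrow\quad \exists\,W\in L^\infty:\ P(X+W)P\text{ has uniform spectral gaps}.
\end{align*}
The first line includes amorphous insulators in three dimensions. The second adds a spectral condition to the Localization Dichotomy of \cite{MMMP,MMP}.

\subsection{Technical Statement of Results}

An operator on $L^2(\R^d)$ has an \emph{exponentially localized kernel} if its kernel is bounded by $C_0e^{-\gamma|x-y|}$ for some $C_0,\gamma>0$.

\begin{definition}\label{def:regular}
An orthogonal projector $P$ on $L^2(\R^d)$ is \emph{regular} if it has a continuous, exponentially localized kernel and, with $k_x=P(\cdot,x)$ and $\pi_x=|k_x\ra\la k_x|$,
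\[
\|\pi_x-\pi_y\|\le\omega(|x-y|)
\]
for an increasing function $\omega$ with $\omega(0+)=0$. It is \emph{real} if its kernel is real.
\end{definition}

For example, let $P$ be the spectral projector of $-\Delta+V$ onto a bounded isolated part of the spectrum, where $d\le3$ and $V$ is real and uniformly locally in $L^2$. Then $P$ is real and regular. The decay is standard \cite{Simon}, and the continuity follows from $H^2\subset C^{1/2}$. The condition on $\pi_x$ is gauge invariant, so it also allows, for instance, a constant magnetic field. Tight-binding models are included by representing the orbitals as Lipschitz bumps with disjoint supports. For them, adding $W$ shifts the position assigned to each orbital by a bounded amount.

\begin{definition}
A self-adjoint operator has \emph{uniform spectral gaps} if there are $\delta>0$ and real numbers $(E_j)_{j\in\Z}$ with $\delta\le E_{j+1}-E_j\le\delta^{-1}$, each at distance at least $\delta$ from the spectrum. The spectral projectors $P_j$ onto $(E_j,E_{j+1})$ are its \emph{band projectors}.
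\end{definition}

\begin{definition}
An orthonormal basis $\{\psi_\alpha\}$ of $\range(P)$ is an \emph{exponentially localized generalized Wannier basis} if $\sup_\alpha\|e^{c|x-\mu_\alpha|}\psi_\alpha\|<\infty$ for some $c>0$ and some points $\mu_\alpha$. It is \emph{$s$-localized} if this holds with the weight $(1+|x-\mu_\alpha|)^s$.
\end{definition}

We write $X_i$ for multiplication by $x_i$, and $X=X_1$.

\begin{theorem}[Main Theorem]\label{thm:real}
Let $d\in\{2,3\}$ and let $P$ be a real regular projector on $L^2(\R^d)$. There is a real function $W\in L^\infty(\R^d)$ such that $P(X+W)P$ has uniform spectral gaps. The bounds on $\|W\|_\infty$ and $\delta^{-1}$ depend only on $C_0,\gamma,\omega$.
\end{theorem}

\begin{corollary}\label{cor:ipp}
For such a $P$, the IPP algorithm succeeds after bounded changes of the coordinate functions. That is, for $d=3$ there are uniformly bounded real functions $W,W_j,W_{jk}$ such that
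\[
P(X_1+W)P,\qquad P_j(X_2+W_j)P_j,\qquad P_{jk}(X_3+W_{jk})P_{jk}
\]
have uniform spectral gaps, where $P_j$ and $P_{jk}$ are the band projectors of the first and second operators. The eigenfunctions of the last operators form an exponentially localized generalized Wannier basis for $P$. For $d=2$ the same holds with two steps.
\end{corollary}

In two dimensions, the \emph{Chern marker} is
\[
C(P)=\lim_{L\to\infty}\frac{2\pi i}{4L^2}\tr\Big(\chi_LP\big[[X_1,P],[X_2,P]\big]P\chi_L\Big),
\]
where $\chi_L$ is the indicator function of $(-L,L]^2$.

\begin{theorem}\label{thm:chern}
Let $P$ be a regular projector on $L^2(\R^2)$, not necessarily real, with $\inf_xP(x,x)>0$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $P$ has an exponentially localized generalized Wannier basis.
\item $P$ has an $s$-localized generalized Wannier basis for some $s>1$.
\item $C(P)=0$.
\item $P(X+W)P$ has uniform spectral gaps for some real $W\in L^\infty(\R^2)$.
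\end{enumerate}
\end{theorem}

The same proof shows that the entanglement spectrum can be gapped by roughening the cut.

\begin{corollary}\label{cor:cut}
Let $P$ be as in Theorem~\ref{thm:real}, or as in Theorem~\ref{thm:chern} with $C(P)=0$. There are $R<\infty$ and a set $U$ with $\{x_1>R\}\subset U\subset\{x_1>-R\}$ such that $\frac12$ is not in the spectrum of $P1_UP$.
\end{corollary}

\subsection{Connection with Previous Work and Discussions}

In Theorem~\ref{thm:chern}, (a)$\Rightarrow$(b) is trivial. The implication (b)$\Rightarrow$(c) is the main theorem of \cite{LS2}, which improves on \cite{MMP}. The implication (d)$\Rightarrow$(a) is the case $\widehat X=X+W$ of a theorem in \cite{LSW}, restated in \cite[Section 3.2]{LS}. Both hold for every projector on $L^2(\R^2)$ with an exponentially localized kernel. We prove (c)$\Rightarrow$(d).

The closest recent result is due to Bols \cite{Bols}, who proved (a)$\Leftrightarrow$(c) on the lattice $\Z^2$. He also reduces the problem to opening a gap for a unitary that lives near a cut and has zero flow. He opens this gap with Lin's theorem and functional calculus, so the perturbation is a general quasi-local operator. Our perturbations are restricted to be multiplication operators, and in three dimensions our cut is a plane.

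The restriction to multiplication operators matters. Put two tight-binding insulators with Chern numbers $1$ and $-1$ on disjoint sets of orbitals. Their sum has a Wannier basis. However, $P(X+W)P$ is a direct sum for every $W$, so it never has uniform spectral gaps. Theorem~\ref{thm:chern} therefore needs a connectedness hypothesis, and the lower bound on the density serves this purpose.

The proof draws on ideas from the theory of disordered conductors. We use networks with random phases \cite{CC}, fictitious absorbing leads \cite{Buttiker}, the exact averaging behind the Lloyd model \cite{Lloyd}, and fractional moments \cite{AM,HJS}. Proposition~\ref{prop:sym} is an instance of the two-dimensional localization predicted under time-reversal symmetry in \cite{AALR}. We prove it by an adaptive decimation, loosely modeled on \cite{MDH}. Proposition~\ref{prop:chain} is akin to localization on a cylinder \cite{ABJ}. No outside localization theorem is used.

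Our function $W$ is bounded, but it is neither small nor slowly varying. Its existence is proved by the probabilistic method, with very poor constants. We do not address the endpoint $s=1$ in (b).

\section{Notation and Conventions}

We write $Q=1-P$. The Hilbert--Schmidt norm is $\|\cdot\|_2$, and $M_{JI}$ is the block of a matrix $M$ with rows in $J$ and columns in $I$. Functions are identified with multiplication operators. The constants $C,c>0$ may change from line to line and depend only on the constants in the standing hypotheses.

Operators of the form $PAP$ are regarded as operators on $\range(P)$. Suppose that $\varphi$ is real and
\begin{equation}\label{eq:osc}
|\varphi(x)-\varphi(y)|\le M(1+|x-y|).
\end{equation}
Schur's test gives $\|[P,\varphi]\|\le CM$. Hence $P\varphi P+Q\varphi Q=\varphi-[P,[P,\varphi]]$ is self-adjoint on the domain of $\varphi$, and its two blocks are self-adjoint. We say that $\varphi$ \emph{has gap $\delta$} if $P\varphi P$ has no spectrum in $(-\delta,\delta)$. For Lipschitz $\chi$, Schur's test also gives $\|[P,\chi]\|\le C\|\nabla\chi\|_\infty$.

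\section{Projected Position Operators and Scattering Networks}\label{sec:outline}

We first reduce the main results to opening a single gap, and then state the theorem that opens it.

\subsection{From One Gap to Wannier Functions}

\begin{proposition}\label{prop:wall}
Let $P$ be as in Theorem~\ref{thm:real}, or as in Theorem~\ref{thm:chern} with $C(P)=0$. There are $\ell,M<\infty$ and $\delta\in(0,1]$ with the following property. For every $E\in\R$, some real function $\varphi_E$ with $|\varphi_E|\le M$ has gap $\delta$ and equals $\pm1$ where $\pm(x_1-E)\ge\ell$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:real} and of (c)$\Rightarrow$(d) in Theorem~\ref{thm:chern}]
Take $R\ge 2\ell+M$ large and put $E_j=(4j+2)R$. Set $\varphi=E_j+\varphi_{E_j}$ on the slab $|x_1-E_j|\le R$, and interpolate linearly in $x_1$ between the slabs. Then $W=\varphi-x_1$ is bounded, and \eqref{eq:osc} holds with a constant independent of $R$.

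Fix $j$ and let $\phi=\varphi-E_j$. Choose a partition of unity $\chi_-+\chi_0+\chi_+=1$ with gradients at most $2/R$, where $\chi_0$ is supported in $|x_1-E_j|\le R$ and $\chi_\pm$ in $\pm(x_1-E_j)\ge R/2$. On the support of $\chi_i$ we have $\phi=\phi_i$, where
\[
\phi_0=\varphi_{E_j},\qquad \phi_\pm=\pm\max(\pm\phi,1).
\]
Each $\phi_i$ has gap $\delta$. Since $\chi_i\phi=\chi_i\phi_i$,
\[
P\phi_iP\chi_iP-P\chi_iP\phi P=P\chi_iQ\phi P-P\phi_iQ\chi_iP=O(R^{-1}).
\]
Thus every $\psi$ in the domain of $P\phi P$ satisfies
\[
\delta\|\psi\|\le\delta\sum_i\|P\chi_i\psi\|\le3\|P\phi\psi\|+CR^{-1}\|\psi\|.
\]
For $R$ large, $\varphi-E_j$ has gap $\delta/6$ for every $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ipp}]
By Lemma~\ref{lem:bands}, the band projectors $P_j$ are real and regular with uniform constants, and unit vectors in $\range(P_j)$ satisfy $\|e^{c|x_1-E_j|}\psi\|\le C$. Apply Theorem~\ref{thm:real} to each $P_j$ with the coordinate $x_2$, and continue. After $d$ steps, unit vectors in each final band satisfy such a bound in every coordinate. By H\"older's inequality they are uniformly exponentially localized about a point that depends only on the band. Such a band has finite rank, because $e^{-c|x|}P$ is compact. It is therefore spanned by eigenfunctions of the last operator.
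\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
Let $\phi=\varphi_0$ on $|x_1|\le R$ and $\phi=\pm M$ on $\pm x_1>R$. For $R$ large, the partition of unity argument above shows that $\phi$ has gap $\delta/6$. Divide the slab $|x_1|\le R$ into small cubes. Choose $U$ so that $M(2\cdot1_U-1)$ has the same mean as $\phi$ on each cube, and equals $\phi$ outside the slab. By Lemma~\ref{lem:disc}, this function has gap $\delta/12$ when the cubes are small enough.
\end{proof}

\subsection{Scattering Networks}

\begin{definition}
A \emph{planar network} with constant $A$ consists of a countable set $\Lambda$ of sites and a unitary $S$ on $\ell^2(\Lambda)$. Each site has a position in $\R^2$, each unit disc contains at most $A$ sites, and
\[
|S_{xy}|\le Ae^{-|x-y|/A}.
\]
Here sites are identified with their positions, which need not be distinct.

The network is \emph{symmetric} if $S_{xy}=S_{yx}$. It is a \emph{chain} if all positions lie on a line, and any two sites in an interval are joined, in both directions, by a path $x_0,\dots,x_m$ in that interval with $|S_{x_{i+1}x_i}|\ge1/A$.
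\end{definition}

Cut a chain into half-lines $I$ and $O$. Its \emph{flow} is
\[
\|S_{OI}\|_2^2-\|S_{IO}\|_2^2=\tr\big(S^*[1_O,S]\big).
\]
Up to sign this is the Fredholm index of $S_{OO}$. So it does not depend on the cut, and it is unchanged by finite rank perturbations that preserve unitarity \cite{Kitaev}.

\begin{theorem}\label{thm:net}
Let $S$ be a symmetric planar network, or a chain with zero flow. There is a diagonal unitary $\zeta$ such that $\|(1-\zeta S)^{-1}\|\le C$, where $C$ depends only on $A$.
\end{theorem}

\subsection{Paper Organization}
Section~\ref{sec:constr} derives Proposition~\ref{prop:wall} from Theorem~\ref{thm:net}. Section~\ref{sec:trans} reduces Theorem~\ref{thm:net} to the vanishing of the transmission through large annuli. That is proved for symmetric networks in Section~\ref{sec:sym} and for chains in Section~\ref{sec:chain}. Appendix~\ref{app:tech} contains technical lemmas, and Appendix~\ref{app:flow} identifies the flow with the Chern marker.

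\section{Construction of $\varphi_E$}\label{sec:constr}

We prove Proposition~\ref{prop:wall}. The hypotheses are invariant under translation, so let $E=0$. Take a large integer $\ell$ and a small mesh size $\eta$ with $1/\eta$ an integer. Put
\[
u(x)=\max(-1,\min(1,x_1/\ell)),\qquad \xi=\sin\tfrac{\pi u}2-i\cos\tfrac{\pi u}2,\qquad h=P\sin(\tfrac{\pi u}2)P.
\]
Divide the slab $|x_1|<\ell$ into cubes of side $\eta$, and let $\Lambda$ be the set of their centers. For $x\in\Lambda$, let $g_x$ be the integral of $\cos(\pi u/2)$ over its cube. These numbers have a positive lower bound depending on $\ell$ and $\eta$. Define
\[
K:\ell^2(\Lambda)\to\range(P),\qquad Ke_x=\sqrt{g_x}\,k_x,\qquad \Gamma=KK^*.
\]
Lemma~\ref{lem:disc} gives $h-i\Gamma=P\xi P+o(1)$ as $\eta\to0$. Also $P\xi P\bar\xi P=P-P\xi Q\bar\xi P=P+O(\ell^{-2})$, and likewise in the other order. Therefore
\begin{equation}\label{eq:G}
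G:=(h-i\Gamma)^{-1}=P\bar\xi P+O(\ell^{-2})+o(1)
\end{equation}
exists. It has an exponentially localized kernel by Lemma~\ref{lem:ct}. Define
\begin{equation}\label{eq:S}
S=1+2iK^*GK.
\end{equation}
The identities $G-G^*=2iG\Gamma G^*=2iG^*\Gamma G$ show that $S$ is unitary. Give $x\in\Lambda$ the position $(x_2,x_3)$ if $d=3$, and $(x_2,0)$ if $d=2$. Then $S$ is a planar network. This is the only use of $d\le3$.

If $P$ is real, then $h$ and $K$ are real, so $S$ is symmetric.

In the setting of Theorem~\ref{thm:chern}, let $x,y$ be neighbors in the grid $\Lambda$. We have $|\la k_y,Gk_x\ra|^2=\tr(\pi_yG\pi_xG^*)$, so regularity and \eqref{eq:G} give
\[
|\la k_y,Gk_x\ra|=P(x,x)+O(\ell^{-1})+o(1).
\]
Fix $\ell$ large and then $\eta$ small. Then $|S_{yx}|$ is bounded below for all neighbors, so $S$ is a chain. Its flow is $C(P)=0$ by Lemma~\ref{lem:flow}.

In either case Theorem~\ref{thm:net} gives $\zeta$. After changing each phase slightly, we may assume that $|1-\zeta_x|\ge c$ while still $\|(1-\zeta S)^{-1}\|\le C$. Write $\zeta=(\lambda+i)/(\lambda-i)$, with $\lambda$ real, diagonal and bounded. Then
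\[
h+K\lambda K^*=G^{-1}+K(\lambda+i)K^*,\qquad 1+(\lambda+i)K^*GK=-\frac{\lambda-i}{2i}(1-\zeta S).
\]
The Woodbury formula gives
\[
(h+K\lambda K^*)^{-1}=G+2iGK(1-\zeta S)^{-1}\zeta K^*G,
\]
which is bounded by a constant.

It remains to replace $K\lambda K^*=\sum_x\lambda_xg_x\pi_x$ by a projected function. Let $b_x$ be the normalized indicator function of the cube of side $\eta'<\eta$ centered at $x$, and put
\[
\varphi_0=\sin\tfrac{\pi u}2+\sum_{x\in\Lambda}\lambda_xg_xb_x .
\]
By Lemma~\ref{lem:disc}, $P\varphi_0P\to h+K\lambda K^*$ in norm as $\eta'\to0$, at a uniform rate. Fixing $\eta'$ small proves Proposition~\ref{prop:wall}.

\section{Vanishing transmission implies a gap}\label{sec:trans}

From now on the $\zeta_x$ are independent and uniform on the unit circle. Think of $S$ as sending incoming amplitudes $a$ to outgoing amplitudes $b=Sa$. To \emph{close} a finite set $D$ is to impose $a_x=\zeta_xb_x$ for $x\in D$. The remaining amplitudes are then related by
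\begin{equation}\label{eq:close}
S^D=S_{D^cD^c}+S_{D^cD}\,\zeta(1-S_{DD}\zeta)^{-1}S_{DD^c}.
\end{equation}
The inverse exists almost surely, since its determinant is a nonzero polynomial in $\zeta$. Closing preserves the classes of contractions, unitaries and symmetric matrices, and it can be done one site at a time in any order.

For a disc $I$ of radius $L$, let $D$ be the concentric annulus with radii $L$ and $4L$, and let $O$ be the set of remaining sites. We call $S^D_{OI}$ the \emph{transmission} of the annulus. Sections~\ref{sec:sym} and~\ref{sec:chain} show that, in both cases of Theorem~\ref{thm:net},
\begin{equation}\label{eq:V}
\E\|S^D_{OI}\|_2^{1/4}\to0\quad\text{as }L\to\infty,\text{ at a rate depending only on }A.
\end{equation}

\begin{lemma}\label{lem:frac}
Let $U$ be an $n\times n$ contraction, $\theta$ a uniform angle, and $p\in\{\frac14,\frac12\}$. For every Hilbert--Schmidt operator $t$ and vector $b$,
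\[
\E\|t(1-e^{i\theta}U)^{-1}b\|^p\le C\|t\|_2^p\|b\|^p,\qquad \E\|(1-\zeta U)^{-1}\|^{1/2}\le Cn^2,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The function $F(z)=\la a,(1-zU)^{-1}a\ra$ has nonnegative real part in the unit disc. So $|F|^p\le C\re F^p$, and the mean value property gives $\E|F(e^{i\theta})|^p\le C\|a\|^{2p}$. By polarization and scaling,
\[
\E|\la a,(1-e^{i\theta}U)^{-1}b\ra|^p\le C\|a\|^p\|b\|^p.
\]
For the first bound, take $a=t^*g$ and average over a standard Gaussian vector $g$ in the range of $t$. For the second, sum over matrix entries and note that $e^{i\theta}\zeta$ has the same law as $\zeta$.
\end{proof}

Given $L$, delete the entries of $S$ with $|x-y|>\sqrt L$, and divide by the norm of the result if it exceeds $1$. This gives a contraction $T$ of range $\sqrt L$ with $\|S-T\|\le Ce^{-c\sqrt L}$. Suppose $|D|\le CL^2$. The second terms of \eqref{eq:close} for $S$ and for $T$ have rank at most $|D|$. The resolvent identity, Cauchy--Schwarz and Lemma~\ref{lem:frac} give
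\begin{equation}\label{eq:compare}
\E\big\|(S^D-S_{D^cD^c})-(T^D-T_{D^cD^c})\big\|_2^{1/4}\le CL^5e^{-c\sqrt L}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:net}, given \eqref{eq:V}]
Fix a small $\epsilon$, then a large $L$, and a site $x$. Put $n=\lfloor\frac13\log_8L\rfloor$ and $L_j=8^j\sqrt L$ for $0\le j\le n$. Let $I_j\subset\Omega_j$ be the discs about $x$ of radii $L_j$ and $4L_j\le L$. Put
\[
D_j=\Omega_j\setminus I_j,\qquad J_j=I_j\setminus\Omega_{j-1}.
\]
Let $t_j$ be the transmission of $D_j$ for $T$. By \eqref{eq:V}, \eqref{eq:compare} and the decay of $S$, we have $\E\|t_j\|_2^{1/4}\le\epsilon$.

Let $\psi_j$ be supported in $\Omega_j$ and solve $(1-\zeta T)\psi_j=e_x$ there. With $o_j=1_{\Omega_j^c}T\psi_j$,
\[
(1-\zeta T)\psi_j=e_x-\zeta o_j\quad\text{on }\Lambda.
\]
The difference $\psi_j-\psi_{j-1}$ solves the equation on $\Omega_j$ with source $\zeta o_{j-1}$, which is supported in $J_j$. Eliminate its values on $\Omega_{j-1}\cup D_j$. Since $T$ has range $\sqrt L$, we obtain
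\[
o_j=t_j(1-\zeta_{J_j}U_j)^{-1}\zeta_{J_j}o_{j-1},\qquad U_j=\big(T^{\Omega_{j-1}\cup D_j}\big)_{J_jJ_j}.
\]
None of $t_j,U_j,o_{j-1}$ depends on the phases in $J_j$, and $t_j$ is independent of $o_{j-1}$. Multiply the phases in $J_j$ by a common uniform phase and apply Lemma~\ref{lem:frac}. This gives
\[
\E\|o_j\|^{1/4}\le C\epsilon\,\E\|o_{j-1}\|^{1/4}.
\]
Hence $\E\|o_n\|^{1/4}\le CL^2(C\epsilon)^n\le L^{-10}$, if $\epsilon$ is a small enough absolute constant. Also $\E\|\psi_n\|^{1/2}\le CL^4$.

Call $x$ \emph{good} if some $\psi^x$ supported within distance $L$ of $x$ satisfies
\[
\|\psi^x\|\le L^{16},\qquad\|(1-\zeta T)\psi^x-e_x\|\le L^{-2}.
\]
By Markov's inequality this fails with probability at most $CL^{-4}$. It is a closed condition on the phases within distance $2L$ of $x$. So each failure event is independent of the family of all but $CL^2$ of the others. For $L$ large, the Lov\'asz local lemma \cite{EL} shows that any finitely many sites can be made good simultaneously. By compactness, some $\zeta$ makes every site good.

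For this $\zeta$, define $\Psi e_x=\psi^x$. The supports have overlap at most $CL^2$, so $\|\Psi\|\le CL^{17}$ and $\|(1-\zeta T)\Psi-1\|\le C/L$. Consequently $\|(1-\zeta S)\Psi-1\|\le\frac12$. Thus $1-\zeta S$ has a right inverse of norm at most $CL^{17}$. Since it is normal, it is invertible with the same bound.
\end{proof}

\section{Symmetric networks have vanishing transmission}\label{sec:sym}

\begin{proposition}\label{prop:sym}
For a symmetric planar network, $\E\|S^D_{OI}\|_2^2\to0$ as $L\to\infty$, at a rate depending only on $A$.
\end{proposition}

We regard $|S_{xy}|^2$ as electrical conductances and reveal the phases in $D$ gradually. The Dirichlet energy decreases on average. We choose the order of the steps so that, at some scale, the conductances have a controlled third moment and no three sites can lower the energy appreciably. Symmetry then forces most of the annulus to contain no open site.

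\subsection{Moves}
Let $S$ be the current symmetric unitary, acting on the sites that are still open. Fix such a site $z$ and write $s=S_{zz}$. For $|r|\le1$, attach a mirror to $z$:
\[
a_z=rb_z+\sqrt{1-|r|^2}\,a_z',\qquad b_z'=\sqrt{1-|r|^2}\,b_z-\bar ra_z'.
\]
With $a_z',b_z'$ as the new amplitudes at $z$, we get a symmetric unitary $S'$. Put $w=r/(1-rs)$. For $x,y\ne z$,
\begin{equation}\label{eq:move}
S'_{xy}=S_{xy}+wS_{xz}S_{zy},\qquad |S'_{xz}|^2=\big(|1+sw|^2-|w|^2\big)|S_{xz}|^2 .
\end{equation}
If $|r|=1$, this closes $z$, and we delete it. Otherwise, closing $z$ in $S'$ with phase $\zeta'$ is the same as closing $z$ in $S$ with phase $(r+\zeta')/(1+\bar r\zeta')$. For uniform $\zeta'$, the law of this phase is harmonic measure seen from $r$.

The condition $|r|<1$ reads $|w|<|1+sw|$. In a \emph{move} at $z$, we let $w$ be the point where a planar Brownian motion started at $0$ leaves one of the following two domains.
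\begin{itemize}
\item \emph{Small move:} the disc $|w|<\frac12$. Then $w$ is uniform on a circle.
\item \emph{Large move:} the set $|w|<\min(1,|1+sw|)$. This closes $z$ with probability at least $\frac13$. Indeed, $|1+sw|\le1$ on the arc $\{|w|=1,\ \re(sw)\le-|s|/2\}$, which is at least a third of the circle.
\end{itemize}
In both cases $|w|\le1$ and $\E w=0$. Moreover $r=w/(1+sw)$ is holomorphic in $w$, so harmonic measure seen from $r$ averages to the uniform measure. By optional stopping we have the following principle.
\begin{quote}
Perform any adaptive, almost surely finite sequence of moves in $D$. Then close the rest of $D$ with independent uniform phases. The result has the law of $S^D$.
\end{quote}

Put $c_{xy}=|S_{xy}|^2$ for $x\ne y$, and $c_{xx}=0$. Then $\sum_yc_{zy}=1-|s|^2\le1$. With $\sigma=\E|w|^2$, equation \eqref{eq:move} gives, for distinct $x,y,z$,
\[
\E c'_{xy}=c_{xy}+\sigma c_{xz}c_{zy},\qquad \E c'_{xz}=\big(1-\sigma(1-|s|^2)\big)c_{xz}.
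\]
So for a bounded symmetric function $p$ that vanishes on the diagonal,
\begin{equation}\label{eq:mean}
\E\sum_{x,y}(c'_{xy}-c_{xy})p(x,y)=\sigma\sum_{x,y}c_{xz}c_{zy}\big(p(x,y)-p(x,z)-p(z,y)\big).
\end{equation}
This also holds when $z$ is closed with a uniform phase and $|s|<1$, since again $\E w=0$. If $|s|=1$, closing $z$ changes nothing.

For a finitely supported real function $f$, define
\[
q^f_x=\sum_yc_{xy}(f_x-f_y)^2,\qquad\cE_f=\sum_xq_x^f,\qquad B=SfS^*-f.
\]

\begin{lemma}\label{lem:move}
Under a move at $z$:
\begin{enumerate}[label=(\roman*)]
\item $\E\cE_f'=\cE_f-2\sigma B_{zz}^2$;
\item $|\cE_f'-\cE_f|\le Cq_z^f$, and hence $\E(\cE_f')^2\le\cE_f^2+C(q_z^f)^2$;
\item $(q^f_x)'\le C(q_x^f+q_z^f)$ for every $x$;
\item $B'_{xy}=B_{xy}+wS_{xz}B_{zy}+\overline{wS_{yz}}\,B_{xz}+|w|^2S_{xz}\overline{S_{yz}}\,B_{zz}$ for $x,y\ne z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \eqref{eq:mean}, because $B_{zz}=\sum_xc_{zx}(f_x-f_z)$. Part (iii) follows from \eqref{eq:move} and the triangle inequality.

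For (ii), subtract a constant so that $f_z=0$. By \eqref{eq:move}, the contributions from row and column $z$, and those quadratic in $w$, are $O(q_z^f)$. What remains is twice the real part of
\[
w\sum_{x,y\ne z}\overline{S_{xy}}S_{xz}S_{zy}\,(f_x^2+f_y^2-2f_xf_y).
\]
The terms with $f_xf_y$ contribute at most $2q_z^f$, since $\|S\|=1$. So do the others, since unitarity gives $\sum_{y\ne z}\overline{S_{xy}}S_{zy}=-s\overline{S_{xz}}$.

For (iv), note that $\la b,Bb\ra=\la a,fa\ra-\la b,fb\ra$ when $b=Sa$. The mirror preserves $|a_z|^2-|b_z|^2$, so $\la b',B'b'\ra=\la b,Bb\ra$. If $b_z'=0$, then $b_z=\bar ra_z$. Together with $a=S^*b$, this gives $b_z=\bar w\sum_{x\ne z}\overline{S_{xz}}\,b_x$. Substitution proves (iv).
\end{proof}

\subsection{Probes}
A \emph{probe} is a sequence of small moves at one, two or three distinct sites.

\begin{lemma}\label{lem:probe}
Let $x,y,z$ be open sites, not necessarily distinct. Suppose that every probe within $\{x,y,z\}$ lowers $\cE_f$ by at most $\eta^2$ in expectation. Then $|S_{xz}S_{zy}B_{yx}|\le C\eta$.
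\end{lemma}

\begin{proof}
A small move at $x$ lowers $\cE_f$ by $\frac12B_{xx}^2$ in expectation. So all three diagonal entries of $B$ are $O(\eta)$.

Let $x\ne y$, and move first at $y$ and then at $x$. After the first move,
\[
B'_{xx}=B_{xx}+2\re(wS_{xy}B_{yx})+\tfrac14c_{xy}B_{yy}.
\]
By Parseval's identity on the circle, this probe lowers $\cE_f$ by at least $\frac14|S_{xy}B_{yx}|^2$. Thus $S_{xy}B_{yx}=O(\eta)$, and likewise for every pair. This proves the lemma when two of the sites coincide.

For distinct sites, move at $z$, then $y$, then $x$. By the preceding bound, $\E|S'_{xy}B'_{yx}|^2\le4\eta^2$, where the primes refer to the move at $z$. By \eqref{eq:move} and Lemma~\ref{lem:move}(iv), the part of $S'_{xy}B'_{yx}$ of frequency one in $w$ is $w(\alpha+\beta+O(\eta))$, where
\[
\alpha=S_{xz}S_{zy}B_{yx},\qquad\beta=S_{xy}S_{yz}B_{zx}.
\]
So $\alpha+\beta=O(\eta)$. Also $|\alpha\beta|\le|S_{xy}B_{yx}|\,|S_{xz}B_{zx}|=O(\eta^2)$. Hence $\alpha=O(\eta)$.
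\end{proof}

\subsection{The decimation}
Center the annulus at $0$, so that $D=\{L<|x|\le4L\}$, and put $D^\circ=\{2L\le|x|\le3L\}$. To keep all sums finite, we use a truncated distance. Define
\[
\chi(x)=\max(0,\min(1,5-|x|/L)),\qquad F(x)=\chi(x)\,(x,L)\in\R^3,\qquad\rho(x,y)=|F(x)-F(y)|.
\]
Then $\rho(x,y)\le C|x-y|$ everywhere, and $\rho(x,y)=|x-y|$ on $D$. Furthermore,
\begin{equation}\label{eq:rho}
|x|\le4L\ \text{ and }\ \rho(x,y)<L\quad\Longrightarrow\quad|x-y|\le6\rho(x,y).
\end{equation}
Indeed, in this case $|y|<5L$, so $|x-y|\le|x-\chi(y)y|+5L(1-\chi(y))$. Put
\[
q_x=\sum_yc_{xy}\rho(x,y)^2,\qquad m_x=\sum_yc_{xy}\rho(x,y)^3,\qquad\cE=\sum_xq_x,\qquad\cM=\sum_xm_x.
\]
Here $\cE=\sum_{i=1}^3\cE_{F_i}$, and $q_x^{3/2}\le m_x$ by H\"older's inequality. Initially $\cE,\cM\le CL^2$.

The \emph{loss} of a probe is the expected decrease of $\cE$ that it causes. The \emph{cost} of a move at $z$ is $q_z^{3/2}$. By \eqref{eq:mean} and the triangle inequality, a move raises $\cM$ in expectation by at most
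\begin{equation}\label{eq:cost}
6q_z\sum_yc_{zy}\rho(z,y)\le6q_z^{3/2}.
\end{equation}

\begin{lemma}\label{lem:decimate}
For every integer $N\ge1$ there are a deterministic $R\in[2,2^N]$ and an almost surely finite sequence of moves in $D$, of total cost $\cC$, after which:
\begin{enumerate}[label=(\roman*)]
\item every open site $x\in D$ has $q_x\ge R^2$;
\item every probe on a set $Z\subset D$ has loss at most $(NR)^{-1}\sum_{x\in Z}m_x$;
\item $\E\cC+\E\cM\le CL^2R$, with $C$ independent of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We run stages $j=1,2,\dots$, with $R_j=2^j$. In stage $j$, apply the following rules until neither applies, breaking ties in a fixed order.
\begin{enumerate}[label=(\Alph*)]
\item If an open site $z\in D$ has $q_z<R_j^2$, make a large move at $z$.
\item Otherwise, if a probe on some $Z\subset D$ has loss greater than $(NR_j)^{-1}\sum_{x\in Z}q_x^{3/2}$, perform it.
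\end{enumerate}
Throughout, $\cE$ is a nonnegative supermartingale.

At the start of stage $j$, the expected number of open sites in $D$ is at most $CL^2/R_j^2$. This is clear for $j=1$, and for $j>1$ each such site has $q_x\ge R_{j-1}^2$. Each large move closes a site with probability at least $\frac13$. So rule (A) is used at most $CL^2/R_j^2$ times on average, at an expected cost of at most $CL^2R_j$.

Let $\Delta_j$ be the expected sum of the losses of the probes in stage $j$. Then $\sum_j\Delta_j\le CL^2$. Each of these probes has loss at least $R_j^2/N$, so the stage ends almost surely. By Lemma~\ref{lem:move}(iii), a probe on $Z$ costs at most $C\sum_{x\in Z}q_x^{3/2}$. The expected cost of the first $j$ stages is therefore at most
\[
CR_j\Big(L^2+N\sum_{i\le j}2^{i-j}\Delta_i\Big).
\]
Since $\sum_{j=1}^N\sum_{i\le j}2^{i-j}\Delta_i\le CL^2$, there is a $j\le N$ for which this is at most $CL^2R_j$. Stop after that stage and set $R=R_j$. Properties (i) and (ii) hold because neither rule applies. The bound on $\cM$ follows from \eqref{eq:cost}, optional stopping and Fatou's lemma.
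\end{proof}

\subsection{Open sites are rare}

\begin{lemma}\label{lem:rare}
Let $\kappa\ge1$ and $r=100\kappa$. Take $N$ large in terms of $\kappa$, and $L>12r2^N$. After the moves of Lemma~\ref{lem:decimate}, every open site $x\in D^\circ$ satisfies
\[
m_x>\kappa R^3\qquad\text{or}\qquad\sum_{y:\,\rho(x,y)\le2rR}m_y>\kappa r^2R^3 .
\]
\end{lemma}

\begin{proof}
Divide $F$ by $R$, so that we may compute with $R=1$, and suppose that both inequalities fail. Let $Z_1$ and $Z_2$ be the sets of open sites within $\rho$-distance $r$ and $2r$ of $x$. They lie in $D$ by \eqref{eq:rho}. Each of their sites has $m_y\ge1$, so $|Z_2|\le\kappa r^2$. By Lemma~\ref{lem:decimate}(ii), Lemma~\ref{lem:probe} applies to all triples in $Z_2$ and each $f=F_i$, with $\eta^2=\kappa r^2/N$.

Let $B^i=SF_iS^*-F_i$ and $v^i_z=\overline{S_{xz}}\,(F_i(z)-F_i(x))$. Then $B^ie_x=Sv^i$, so
\[
q_x=\sum_i\|v^i\|^2=\sum_i\|B^ie_x\|^2=\sum_i\la B^ie_x,Sv^i\ra .
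\]
The third moments control the distant sites:
\[
\sum_i\|1_{Z_1^c}v^i\|^2\le\frac{m_x}r\le\frac{q_x}{100},\qquad \|S_{Z_2^cZ_1}\|_2^2\le r^{-3}\sum_{z\in Z_1}m_z\le\frac1{100}.
\]
By Cauchy--Schwarz,
\[
q_x\le\frac{q_x}5+r\sum_i\sum_{y\in Z_2,\,z\in Z_1}|B^i_{yx}S_{yz}S_{xz}|.
\]
Since $S_{yz}=S_{zy}$, each summand is at most $C\eta$ by Lemma~\ref{lem:probe}. So $q_x\le Cr(\kappa r^2)^2\eta$. For $N$ large this contradicts $q_x\ge1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sym}}
We choose large constants $H$, $\kappa$, $N$ in this order, and then let $L\to\infty$. Perform the moves of Lemma~\ref{lem:decimate}. Cover $D^\circ$ by $O(L^2/R^2)$ disjoint squares $\square$ of side $R$. Call a square \emph{occupied} if it contains an open site of $D^\circ$.

By Lemma~\ref{lem:rare} and \eqref{eq:rho}, an occupied square has $\sum m_y>\kappa R^3$ over the square itself, or $\sum m_y>\kappa r^2R^3$ over its $12rR$-neighborhood. These neighborhoods have overlap at most $Cr^2$. Hence
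\begin{equation}\label{eq:occ}
\E\,\#\{\text{occupied squares}\}\le\frac{C\,\E\cM}{\kappa R^3}\le\frac{CL^2}{\kappa R^2}.
\end{equation}

Next we show that these few squares cannot carry much energy. For a square with center $a$ and for $i=1,2$, choose a function $f_{\square,i}$ equal to $(y_i-a_i)/(HR)$ on $|y-a|\le2HR$. We take it to vanish on $|y-a|\ge3HR$ and to have Lipschitz constant at most $C/(HR)$. Because the network is planar, initially $\cE_{f_{\square,i}}\le C$. By \eqref{eq:rho} and the bounded overlap of the supports, at all times
\[
\sum_{\square,i}\big(q_z^{f_{\square,i}}\big)^2\le C_H\min(1,q_z/R^2)^2\le C_H\,q_z^{3/2}/R^3,
\]
where $C_H$ depends on $H$. Lemma~\ref{lem:move}(ii) now shows that, after all the moves,
\begin{equation}\label{eq:second}
\E\sum_{\square,i}\cE_{f_{\square,i}}^2\le CL^2/R^2+C_H\,\E\cC/R^3\le C_HL^2/R^2 .
\end{equation}

Split the sum $\sum_{x\in D^\circ}q_x$ according to whether $\rho(x,y)>HR$. This gives
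\[
\sum_{x\in D^\circ}q_x\le\frac{\cM}{HR}+(HR)^2\sum_{\square\text{ occupied}}\ \sum_i\cE_{f_{\square,i}} .
\]
By \eqref{eq:occ}, \eqref{eq:second} and Cauchy--Schwarz, its expectation is at most $(CH^{-1}+C_H\kappa^{-1/2})L^2$.

Finally, let $f(x)=\max(0,\min(1,3-|x|/L))$. If $x\in D^\circ$, then $|f_x-f_y|\le6\rho(x,y)/L$ by \eqref{eq:rho}. If neither $x$ nor $y$ is in $D^\circ$ and $f_x\ne f_y$, then $\rho(x,y)\ge L/6$. Therefore
\[
\E\cE_f\le\frac C{L^2}\,\E\sum_{x\in D^\circ}q_x+\frac{C\,\E\cM}{L^3}\le\frac CH+\frac{C_H}{\sqrt\kappa}+\frac{C2^N}L .
\]
Now close the rest of $D$. By \eqref{eq:mean}, this does not increase $\E\cE_f$. The resulting unitary has the law of $S^D$, for which $\cE_f=2\|S^D_{OI}\|_2^2$. The last bound can be made arbitrarily small. This proves Proposition~\ref{prop:sym}, and with it \eqref{eq:V} for symmetric networks.

\section{Chains with zero flow have vanishing transmission}\label{sec:chain}

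Let $S$ be a chain with zero flow, and choose any origin on its line. Put
\[
I=(-\infty,0],\qquad D=(0,\ell],\qquad O=(\ell,\infty),\qquad\Sigma=S^D,\qquad\tau_\ell=\|\Sigma_{OI}\|_2^2 .
\]
Since $\Sigma\oplus1_D$ is a finite rank perturbation of $S$, we also have $\tau_\ell=\|\Sigma_{IO}\|_2^2$.

\begin{proposition}\label{prop:chain}
$\E\tau_\ell^{1/8}\to0$ as $\ell\to\infty$, at a rate depending only on $A$.
\end{proposition}

This implies \eqref{eq:V} for chains. An annulus may be centered at a site, as in Section~\ref{sec:trans}, and then consists of two intervals. For the truncation $T$, its transmission is the direct sum of the transmissions of these intervals. By \eqref{eq:compare} and the decay of $S$, we may pass between $S$ and $T$ for each of them.

\begin{proof}
\emph{Monotonicity.} Close a further interval $J$ adjacent to $D$. This changes $\Sigma_{II}$ by
\[
\Phi(\zeta)=\Sigma_{IJ}\,\zeta(1-\Sigma_{JJ}\zeta)^{-1}\Sigma_{JI}.
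\]
The function $\Phi$ is bounded and holomorphic in the polydisc, has rank at most $|J|$, and vanishes at $0$. Since $\tau_\ell=\tr(1-\Sigma_{II}^*\Sigma_{II})$, closing $J$ lowers $\tau_\ell$ in conditional expectation by $\E_{\zeta_J}\|\Phi\|_2^2$. Thus $\tau_\ell$ is a nonnegative supermartingale, and $\tau_0\le C$.

\emph{Distant entries change little.} Row $z$ of $\Sigma-S_{D^cD^c}$ is $\sum_{y\in D}S_{zy}\varrho_y$, where $\varrho_y$ is row $y$ of $\zeta(1-S_{DD}\zeta)^{-1}S_{DD^c}$. Close $y$ last, and let $s$ be its diagonal entry just before. Then $\|\varrho_y\|^2=(1-|s|^2)/|1-\zeta_ys|^2$, which has mean at most $1$. So row $z$ has mean square norm at most $Ce^{-c\dist(z,D)}$. The same holds for columns, by transposition.

Fix $\epsilon>0$ and put $\eta=\min(1/(2A),\sqrt\epsilon/10)$. Choose $n$, depending only on $\epsilon$ and $A$, so large that the following two statements hold.
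\begin{itemize}
\item The blocks of $S$ between half-lines at distance $n$ have Hilbert--Schmidt norm at most $\eta$.
\item With probability at least $1-\epsilon$, the rows and columns of $\Sigma-S_{D^cD^c}$ beyond $\ell+n$ have total squared norm at most $\eta^2$.
\end{itemize}
Assume that this event occurs and that $\tau_\ell\ge\epsilon$. Let $J=(\ell,\ell+2n]$, and divide it into a near half and a far half. Let $\nu=Cn$ be a bound for $|J|$.

\emph{There is a path from $I$ back to $I$.} Call $\|\Sigma_{Z'Z}\|_2^2$ the flux from $Z$ to $Z'$. Put $\beta=\min(\eta^2,\epsilon/(10(\nu+1)^2))$. Form a directed graph on the sites of $J$ and one extra vertex $I$, with an edge wherever the flux is at least $\beta$. The far half is strongly connected, by the chain condition.

Let $Z\subset J$ be the set of sites reachable from $I$. Suppose that $Z$ misses the far half and has no edge to $I$. Then the flux into $Z$ from its complement is at least $\epsilon-4\eta^2-\nu\beta>\epsilon/2$. The flux out of $Z$ is at most $\nu(\nu+1)\beta+4\eta^2<\epsilon/2$. Unitarity makes these fluxes equal, which is a contradiction.

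So either $I$ lies on a cycle, or the far half can be reached from $I$. Apply the same argument to $\Sigma^*$, using $\|\Sigma_{IO}\|_2^2\ge\epsilon$. Either $I$ lies on a cycle, or $I$ can be reached from the far half. In all cases $I$ lies on a cycle.

\emph{The path lowers the transmission.} Among the cycles $I\to z_1\to\dots\to z_m\to I$ whose steps have nonzero flux, take a shortest one. No other ordering of its sites is such a cycle, because $z_i$ is at distance $i$ from $I$. So the Taylor coefficient of $\zeta_{z_1}\cdots\zeta_{z_m}$ in $\Phi$ is a single nonzero product.

Consider the sum of the squared Hilbert--Schmidt norms of the multilinear Taylor coefficients of $\Phi$. It is a continuous function of the three matrices $\Sigma_{JJ}$, $\Sigma_{IJ}^*\Sigma_{IJ}$ and $\Sigma_{JI}\Sigma_{JI}^*$, which have size at most $\nu$. It is positive on the compact set of such data that admit a cycle with all fluxes at least $\beta$. By Parseval's identity, $\E_{\zeta_J}\|\Phi\|_2^2\ge c(\epsilon,A)>0$.

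We have shown that
\[
\E\tau_{\ell+2n}\le\E\tau_\ell-c(\epsilon,A)\big(\PP(\tau_\ell\ge\epsilon)-\epsilon\big).
\]
Hence $\PP(\tau_\ell\ge\epsilon)\le2\epsilon$ for some $\ell\le\ell_0(\epsilon,A)$. The supermartingale property then gives $\PP(\tau_{\ell'}\ge\sqrt\epsilon)\le2\epsilon+\sqrt\epsilon$ for all $\ell'\ge\ell_0$. Together with $\E\tau_{\ell'}\le C$, this proves the proposition.
\end{proof}

\appendix

\section{Technical Lemmas}\label{app:tech}

In this appendix $P$ is regular.

\begin{lemma}[Discretization]\label{lem:disc}
Let $\mu$ be a signed measure with total variation at most $M$ on each unit cube. Suppose it is carried by disjoint sets of diameter at most $\eta\le1$, each of total mass zero. Then $\|\int\pi_x\,d\mu(x)\|\le CM\omega(\eta)^{1/2}$.
\end{lemma}

\begin{proof}
Replace $\pi_x$ by $\pi_x-\pi_{x'}$, where $x'$ is a fixed point of the set containing $x$. The kernel of this difference at $(y,z)$ is $\la k_y,(\pi_x-\pi_{x'})k_z\ra$. It is bounded by $C\omega(\eta)$, and also by $Ce^{-\gamma|y-x|-\gamma|z-x|}$. Take the geometric mean of these bounds, integrate, and apply Schur's test.
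\end{proof}

\begin{lemma}[Combes--Thomas bound]\label{lem:ct}
Let $H=\varphi+a+H_0$ have a bounded inverse, where $\varphi$ is a real function, $a$ is a scalar, and $H_0$ has an exponentially localized kernel. For small $c>0$ and all bounded $1$-Lipschitz functions $g$,
\[
\|(1+|\varphi|)\,e^{cg}H^{-1}e^{-cg}\|\le C.
\]
In particular $PH^{-1}P$ has an exponentially localized kernel.
\end{lemma}

\begin{proof}
By Schur's test, conjugation by $e^{cg}$ changes $H$ by an operator of norm $O(c)$. So the conjugated inverse is bounded. Its product with $\varphi$ is bounded because $H-\varphi$ is bounded. For the kernel $\la k_x,H^{-1}k_y\ra$, take $g=\min(|\cdot-y|,|x-y|)$.
\end{proof}

For an operator on $\range(P)$ with an exponentially localized kernel, we apply this lemma after adding $Q$.

\begin{lemma}[Band projectors]\label{lem:bands}
Suppose $W$ is bounded and $P(X+W)P$ has uniform spectral gaps. Then the band projectors $P_j$ are regular, uniformly in $j$, and they are real if $P$ is real. Moreover $\|e^{c|x_1-E_j|}\psi\|\le C\|\psi\|$ for $\psi\in\range(P_j)$.
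\end{lemma}

\begin{proof}
Let $\varphi=x_1+W-E_j$, and let $z$ lie on the circle with diameter $[0,E_{j+1}-E_j]$. The operator
\[
H_z=P(\varphi-z)P+Q(\varphi+i)Q
\]
has a uniformly bounded inverse, and it has the form required in Lemma~\ref{lem:ct}. Since $P_j=-\frac1{2\pi i}\oint H_z^{-1}P\,dz$, the kernel of $P_j$ is exponentially localized, and
\[
\|(X-E_j)e^{cg}P_je^{-cg}\|\le C_1 .
\]
The columns of $P_j$ are $P_jk_x$, so the same modulus $\omega$ applies. Spectral projectors of a real operator are real.

Let $\psi\in\range(P_j)$ and $g=\min(|x_1-E_j|,n)$. Then $\|(X-E_j)e^{cg}\psi\|\le C_1\|e^{cg}\psi\|$. So at least three quarters of $\|e^{cg}\psi\|^2$ comes from the slab $|x_1-E_j|\le2C_1$. Hence $\|e^{cg}\psi\|\le C\|\psi\|$, and we let $n\to\infty$.
\end{proof}

\section{The Flow and the Chern Marker}\label{app:flow}

The following is a form of the bulk--edge correspondence; compare \cite{Kitaev,EGS,Bols}.

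\begin{lemma}\label{lem:flow}
For $d=2$, $\ell$ large and $\eta$ small, the flow of the network \eqref{eq:S} equals $C(P)$.
\end{lemma}

\begin{proof}
Let $\Theta_i$ be the indicator function of $\{x_i>0\}$, and let $\Theta=P\Theta_2P$. Let $\cI$ be the set of operators $a=PaP$ whose kernel is bounded by $Ce^{-c|x-y|-c|x_1|}$ for some $C,c>0$. It is an ideal among the operators on $\range(P)$ with exponentially localized kernels.

For $a\in\cI$, the operator $\Theta_2a(1-\Theta_2)$ is trace class. Indeed, it is the sum over unit squares $\square$ of $\Theta_2P1_\square\cdot1_\square a(1-\Theta_2)$, and the products of the Hilbert--Schmidt norms are summable. The same holds for $(1-\Theta_2)a\Theta_2$. So $[\Theta_2,a]$ is trace class, and its trace is zero because it is off-diagonal. Since $Q[\Theta_2,a]Q=0$,
\begin{equation}\label{eq:ideal}
\tr[\Theta,a]=0\qquad(a\in\cI).
\end{equation}
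The same decomposition shows that $[PvP,\Theta]=P[[v,P],[\Theta_2,P]]P$ is trace class whenever $v(x_1)$ is bounded and is constant on each side of a slab.

\emph{The marker.} By \eqref{eq:ideal} and its analogue with the coordinates exchanged, the trace of $P[[\Theta_1,P],[\Theta_2,P]]P$ does not change when the two steps are translated to meet at a point $p$. The diagonal of its kernel at $x$ decays exponentially in $|x-p|$. Its integral over $p\in\R^2$ is the diagonal of $P[[X_1,P],[X_2,P]]P$ at $x$. Restricting $x$ to $(-L,L]^2$ and restricting $p$ to $(-L,L]^2$ give double integrals that differ by $O(L)$. Therefore
\[
C(P)=2\pi i\tr[P\Theta_1P,\Theta]=\pi i\tr[PuP,\Theta],
\]
where the second equality uses \eqref{eq:ideal} again.

\emph{The flow.} For invertible $U$ on $\range(P)$ with $[\Theta,U]$ trace class, put $\mathsf w(U)=\tr(U^{-1}[\Theta,U])$. This functional is additive under products. With $O=\{x\in\Lambda:x_2>0\}$, the operator $\Theta K-K1_O$ is trace class, since the norms of its columns are summable. Use cyclicity of the trace and the identity $K(1+2iK^*GK)^{-1}=(1+2i\Gamma G)^{-1}K$. They give
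\[
\tr\big(S^{-1}[1_O,S]\big)=\mathsf w(1+2i\Gamma G)=\mathsf w(h+i\Gamma)-\mathsf w(h-i\Gamma).
\]
Now
\[
\frac{d}{dt}\big(e^{-itPuP}Pe^{itu}P\big)=ie^{-itPuP}PuQe^{itu}P
\]
lies in $\cI$ and has norm $O(\ell^{-2})$. Together with Lemma~\ref{lem:disc}, this shows that $h\pm i\Gamma$ differs from the unitary $\pm ie^{\mp i\pi PuP/2}$ by an element of $\cI$ of small norm. The segment $U_t$ joining them consists of invertible operators. By Lemma~\ref{lem:ct} and \eqref{eq:ideal},
\[
\frac d{dt}\mathsf w(U_t)=\tr[\Theta,U_t^{-1}\dot U_t]=0.
\]
Finally, Duhamel's formula gives $\mathsf w(e^{zPuP})=z\tr[\Theta,PuP]$. So the flow is $\pi i\tr[PuP,\Theta]=C(P)$.
\end{proof}

\end{document}
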